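\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\rn}{\mathbf R^n}
\newcommand{\crec}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\MR}{M_{\mathcal R}}
\newcommand{\cMR}{\mathcal M_{\mathcal R}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\la}{\lambda}

\begin{document}

\title[Weighted endpoint estimates]{Weighted endpoint estimates for the
multilinear strong maximal function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sharp distributional estimate of Grafakos, Liu, P\'erez, and Torres for
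the multilinear strong maximal function is extended from Lebesgue measure to
an arbitrary weight, with the strong maximal function of the weight on the
right hand side. In particular, the Fefferman--Stein inequality for the strong
maximal function is proved for all weights and in all dimensions, on $L^p$ and
at the $L(\log L)^{n-1}$ endpoint. The sharp estimate is also established for
multiple $A_{\vec P}$ weights when some or all of the exponents equal one.
\end{abstract}

\maketitle

\section{Introduction}

Much of the weighted theory of maximal functions rests on covering lemmas. For
cubes these lemmas are compatible with any measure. For rectangles they have
been available only for weights satisfying an $A_\infty$ condition, and this
restriction has been inherited by the linear and the multilinear theory alike.
In this article we prove a covering theorem for rectangles that holds for every
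weight, and we apply it to endpoint estimates.

Let $n\ge2$, let $\crec$ be the family of open rectangles in $\rn$ with sides
parallel to the axes, and write $\av f_R=|R|^{-1}\int_Rf$. The strong maximal
function and its multilinear version are
\[
\MR f(x)=\sup_{x\in R\in\crec}\av{|f|}_R,\qquad
\cMR(\vec f\,)(x)=\sup_{x\in R\in\crec}\prod_{i=1}^m\av{|f_i|}_R .
\]
With $\Phi_n(t)=t\log^{n-1}(e+t)$, the theorem of Jessen, Marcinkiewicz, and
Zygmund \cite{JMZ} reads
\begin{equation}\label{JMZ}
|\{\MR f>\la\}|\le C_n\int_{\rn}\Phi_n(|f|/\la)\,dx .
\end{equation}
The operator $\cMR$ was introduced by Grafakos, Liu, P\'erez, and Torres, who
proved in \cite[Theorem 3.1]{GLPT} the sharp estimate
\begin{equation}\label{GLPT}
|\{\cMR(\vec f\,)>\la^m\}|\le
C\prod_{i=1}^m\Big(\int_{\rn}\Phi_n^{(m)}(|f_i|/\la)\,dx\Big)^{1/m},
\end{equation}
where $\Phi_n^{(m)}$ is the $m$-fold composition of $\Phi_n$. They also showed
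that, when all $p_i>1$, the weighted bounds for $\cMR$ are governed by the
rectangular version $A_{\vec P,\crec}$ of the multiple weights of Lerner et al
\cite{LOPTT}. The weighted endpoint $p_1=\dots=p_m=1$ was left as an open
problem in \cite[Section 2.4]{GLPT}.

A weighted form of \eqref{GLPT} can be sought in a second direction as well.
Fefferman and Stein \cite{FS} proved that the Hardy--Littlewood operator $M$
maps $L^1(Mw)$ to $L^{1,\infty}(w)$, and $L^p(Mw)$ to $L^p(w)$, for every
weight $w$. The analogous statements for rectangles are
\begin{align}
w(\{\MR f>\la\})&\le C\int_{\rn}\Phi_n(|f|/\la)\,\MR w\,dx,\label{FS1}\\
\int_{\rn}(\MR f)^p\,w\,dx&\le C\int_{\rn}|f|^p\,\MR w\,dx,
\qquad 1<p<\infty.\label{FSp}
\end{align}
For $w\in A_{\infty,\crec}$, and with $C$ depending on $w$, \eqref{FSp} is due
to Lin \cite{Lin} and P\'erez \cite{P}. Under the same assumption \eqref{FS1}
is due to Mitsis \cite{Mi} for $n=2$ and to Luque and Parissis \cite{LP} for
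all $n$; the case $w\in A_{1,\crec}$ goes back to Bagby and Kurtz \cite{BK}.
For arbitrary weights, the known results have an iterated maximal function in
place of $\MR w$. Saito and Tanaka \cite{ST} proved \eqref{FS1} in the plane
with $\MR Mw$, and Tanaka \cite{T} obtained $L^p$ bounds in $\rn$ with a
composition of $n$ maximal operators. Zhang, Saito, and Xue \cite{ZSX} extended
both kinds of $L^p$ results to $\cMR$. As far as we know, the validity of
\eqref{FS1} and \eqref{FSp} for all weights has remained open even for $n=2$.

We prove the following results.

\smallskip
1. Estimate \eqref{GLPT} holds with an arbitrary weight $w$ on the left and
$\MR w$ on the right, with the same function $\Phi_n^{(m)}$ and a constant
independent of $w$. In particular \eqref{FS1} and \eqref{FSp} hold for all
weights. See Theorem \ref{main} and Corollary \ref{strong}.

2. Estimate \eqref{GLPT} holds for all multiple weights in
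$A_{(1,\dots,1),\crec}$, again with $\Phi_n^{(m)}$. This is the endpoint
estimate left open in \cite{GLPT}. See Theorem \ref{bump} and Corollary
\ref{AP}.

3. Both results hold for all exponents $1\le p_i<\infty$, with $\Phi_n^{(k)}$
in place of $\Phi_n^{(m)}$, where $k$ is the number of exponents equal to one.
For $k\ge1$ this function is optimal in each entry.

\smallskip
The usual proofs discard every rectangle that is half covered by the ones
selected before it, and the $A_\infty$ condition is needed to recover the
weight of what was discarded. For the first result we discard nothing. We
spread over each rectangle the weight of its new part, and we show that the sum
of the resulting functions is exponentially integrable on the sets where
$\MR w$ is bounded. The main tool is an inequality modelled on Merryfield's
lemma \cite{Me} from the theory of product Hardy spaces.

Section \ref{statements} contains the statements, and Section \ref{cover} the
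covering theorem. The estimates for arbitrary weights are proved in Section
\ref{arbitrary}, and those for multiple weights in Section \ref{multiple}.

\section{Weighted endpoint theory for the basis of rectangles}
\label{statements}

\subsection{Notation and classical facts}

Throughout, $m\ge1$ and
\[
1\le p_1,\dots,p_m<\infty,\qquad \frac1p=\sum_{i=1}^m\frac1{p_i},\qquad
k=\#\{i:p_i=1\},\qquad \nu_{\vec w}=\prod_{i=1}^mw_i^{p/p_i}.
\]
We put $L(t)=\log^{n-1}(e+t)$ and $\Phi_n^{(0)}(t)=t$. Then
$\Phi_n^{(k)}(t)\approx tL(t)^k$ and $L(st)\lesssim L(s)L(t)$. A \emph{weight}
is a nonnegative locally integrable function. Infima of functions are essential
infima, and $0\cdot\infty=0$.

For $1<q<\infty$, a weight $w$ is in $A_{q,\crec}$ if
$\sup_R\av w_R\av{w^{1-q'}}_R^{q-1}<\infty$, and $A_{\infty,\crec}$ is the
union of these classes. It contains the class $A_{1,\crec}$ defined by
$\MR w\le Cw$. If $w\in A_{q,\crec}$ with $1<q<\infty$, then $\MR$ is bounded
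on $L^q(w)$, and there are $r>1$ and $C$ such that
$\av{w^r}_R^{1/r}\le C\av w_R$ for all $R\in\crec$; see
\cite[Chapter IV]{GR}.

\subsection{The case of arbitrary weights}

\begin{theorem}\label{main}
There is a constant $C$, depending only on $n$ and $p_1,\dots,p_m$, such that
for every weight $w$, all $\vec f$ and all $\la>0$,
\begin{equation}\label{maineq}
w(\{\cMR(\vec f\,)>\la^m\})^{1/p}\le
C\prod_{i=1}^m\big\|\Phi_n^{(k)}(|f_i|/\la)\big\|_{L^{p_i}(\MR w)}.
\end{equation}
In particular,
\[
w(\{\cMR(\vec f\,)>\la^m\})\le C_{m,n}\prod_{i=1}^m
\Big(\int_{\rn}\Phi_n^{(m)}(|f_i|/\la)\,\MR w\,dx\Big)^{1/m}.
\]
If $k\ge1$, then \eqref{maineq} fails for $w=1$ as soon as $\Phi_n^{(k)}$ is
replaced, in a single factor, by a function $\Psi\ge0$ with $\Psi(0)=0$ and
$\Psi(t)=o(\Phi_n^{(k)}(t))$ as $t\to\infty$.
\end{theorem}

The second estimate is \eqref{GLPT} when $w=1$, and \eqref{FS1} when $m=1$.
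For $w=1$, $m=2$ and $k=1$, \eqref{maineq} lowers the function $\Phi_n^{(2)}$
in \cite[Corollary 7.2]{GLPT} to $\Phi_n$.

Away from the endpoint each entry may carry its own weight. The next statement
removes both the $A_\infty$ assumption and the iterated maximal functions from
the bounds for $\cMR$ in \cite{ZSX}.

\begin{corollary}\label{strong}
If all $p_i>1$, then for arbitrary weights $w_1,\dots,w_m$, with $C$
independent of the weights,
\[
\|\cMR(\vec f\,)\|_{L^p(\nu_{\vec w})}\le
C\prod_{i=1}^m\|f_i\|_{L^{p_i}(\MR w_i)}.
\]
\end{corollary}

At the endpoint we can treat $m$ unrelated weights with an arbitrarily small
loss in the power of the logarithm. We do not know whether $a=m(n-1)$ is
admissible in the next result.

\begin{theorem}\label{unrelated}
Let $m\ge2$, $p_1=\dots=p_m=1$ and $a>m(n-1)$. For arbitrary weights
$w_1,\dots,w_m$ and all $\la>0$,
\[
\nu_{\vec w}(\{\cMR(\vec f\,)>\la^m\})\le C_{m,n,a}\prod_{i=1}^m
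\Big(\int_{\rn}\frac{|f_i|}\la\log^a\Big(e+\frac{|f_i|}\la\Big)
\MR w_i\,dx\Big)^{1/m}.
\]
\end{theorem}

\subsection{The case of multiple weights}

In this subsection $w_1,\dots,w_m$ are positive measurable functions, not
necessarily locally integrable. For a weight $\nu$ and $r\ge1$ consider the
condition
\begin{equation}\label{bumpeq}
\sup_{R\in\crec}\ \av\nu_R\prod_{p_i=1}\big(\inf_Rw_i\big)^{-p}
\prod_{p_i>1}\big\langle w_i^{(1-p_i')r}\big\rangle_R^{p/(p_i'r)}<\infty .
\end{equation}
For $r=1$ and $\nu=\nu_{\vec w}$ it defines the class $A_{\vec P,\crec}$. For
example $(|x_1|^{-1},1)\in A_{(1,1),\crec}$, although the maximal function of
$|x_1|^{-1}$ is identically infinite. Such weights are therefore out of reach
of the preceding theorems.

\begin{theorem}\label{bump}
Suppose that $\nu\in A_{\infty,\crec}$ and that \eqref{bumpeq} holds for some
$r>1$. Then there is a constant $C$ such that for all $\vec f$ and $\la>0$,
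\begin{equation}\label{multeq}
\nu(\{\cMR(\vec f\,)>\la^m\})^{1/p}\le
C\prod_{i=1}^m\big\|\Phi_n^{(k)}(|f_i|/\la)\big\|_{L^{p_i}(w_i)}.
\end{equation}
\end{theorem}

The case $k=0$ is \cite[Theorem 2.3]{GLPT} for the basis $\crec$. When $k=m$,
the number $r$ does not appear in \eqref{bumpeq}.

\begin{corollary}\label{AP}
If $\vec w\in A_{\vec P,\crec}$, then \eqref{multeq} holds with
$\nu=\nu_{\vec w}$. In particular, for $\vec w\in A_{(1,\dots,1),\crec}$,
\[
\nu_{\vec w}(\{\cMR(\vec f\,)>\la^m\})\le C\prod_{i=1}^m
\Big(\int_{\rn}\Phi_n^{(m)}(|f_i|/\la)\,w_i\,dx\Big)^{1/m}.
\]
\end{corollary}

Indeed, $\vec w\in A_{\vec P,\crec}$ implies that
$\nu_{\vec w}\in A_{mp,\crec}$, and that $w_i^{1-p_i'}\in A_{mp_i',\crec}$
whenever $p_i>1$. This is \cite[Theorem 3.6]{LOPTT}, whose proof uses only
H\"older's inequality on a fixed set and so applies to rectangles, as observed
in \cite{GLPT}. The reverse H\"older inequality then gives \eqref{bumpeq} for
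some $r>1$.

\subsection{Reduction to dyadic rectangles}\label{reduction}

By the one-third trick, every interval lies in an interval at most six times as
long from one of the two dyadic grids
$\{2^{-j}([0,1)+l+(-1)^j\beta):j,l\in\mathbf Z\}$, $\beta\in\{0,1/3\}$. Hence
$\{\cMR(\vec f\,)>6^{mn}\}$ is covered by the rectangles $R$, taken from $2^n$
product grids, for which
\begin{equation}\label{big}
\prod_{i=1}^m\av{|f_i|}_R>1 .
\end{equation}
The Young functions above are doubling. By homogeneity and monotone
convergence, it therefore suffices to prove each distributional estimate with
$f_i\ge0$, with $\la=1$ on the right, and with the level set replaced by a
finite union of rectangles from one product grid that satisfy \eqref{big}. From
now on such a grid is fixed, and its members are called dyadic.

\section{A covering theorem for an arbitrary weight}\label{cover}

Let $R_j=I_j\times J_j\subset\R\times\R^{n-1}$, $1\le j\le N$, be dyadic
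rectangles. We order them and define their new parts by
\begin{equation}\label{order}
|I_1|\ge|I_2|\ge\dots\ge|I_N|,\qquad E_j=R_j\setminus\bigcup_{i<j}R_i .
\end{equation}
The ordering, and the slicing argument that exploits it, come from C\'ordoba
and Fefferman \cite{CF}. For $A_\infty$ weights and a sparse subfamily, the
function $T$ below was estimated in \cite{LP}.

\begin{theorem}\label{covering}
Assume \eqref{order}. Let $w$ be any weight and set
$T=\sum_j w(E_j)|R_j|^{-1}\chi_{R_j}$. Then for all $t,\la>0$,
\begin{equation}\label{exp}
|\{T>t\la,\ \MR w\le\la\}|\le
\exp\big(1-c_nt^{\frac1{n-1}}\big)\Big|\bigcup_jR_j\Big|,
\end{equation}
where $c_n>0$. Moreover, if $g\ge0$ vanishes outside $\{\MR w\le\la\}$, then
for every set of indices $S$ and every $\tau>0$,
\begin{equation}\label{dual}
\sum_{j\in S}w(E_j)\av g_{R_j}\le C_n\la
\Big(\int_{\rn}g\log^{n-1}(e+g/\tau)\,dx
+\tau\Big|\bigcup_{j\in S}R_j\Big|\Big).
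\end{equation}
\end{theorem}

\subsection{Dyadic differences}

We work in $\R^d$, $d\ge1$; in the end $d=n-1$. Fix a small dyadic length
$\delta$. In all sums in this section, $I$ denotes a dyadic interval, and $J$
and $Q$ denote dyadic rectangles, \emph{whose sides have length at least
$\delta$}. If $I_\pm$ are the halves of $I$, set
\[
D_Iu=\tfrac12\big(\av u_{I_+}-\av u_{I_-}\big)\quad\text{if }|I|>\delta,
\qquad D_Iu=\av u_I\quad\text{if }|I|=\delta .
\]
For $Q=I_1\times\dots\times I_d$ let $D_Q=D_{I_d}\cdots D_{I_1}$, each factor
acting in its own variable. If $|I|>\delta$, then
\[
\sum_\pm|I_\pm|\av u_{I_\pm}\av v_{I_\pm}=|I|\av u_I\av v_I+|I|\,D_Iu\,D_Iv .
\]
Telescoping this identity in each variable, we obtain for every dyadic $R$ with
sides at least $\delta$
\begin{equation}\label{parseval}
|R|\av u_R\av v_R=\sum_{Q\subset R}\varepsilon_Q|Q|\,D_Qu\,D_Qv,
\qquad\varepsilon_Q=\pm1 .
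\end{equation}

\subsection{Some lemmas}

In the first two lemmas $0<\theta\le1/2$ and $q=1+\theta$. The first is a
convexity computation of a standard kind.

\begin{lemma}\label{bessel}
For bounded $f\ge0$ on $\R^d$,
\[
\sum_{Q:\,\av f_Q>0}|Q|\,(D_Qf)^2\av f_Q^{q-2}\le(9/\theta)^d\int_{\R^d}f^q .
\]
\end{lemma}

\begin{proof}
Let $s=1-\theta=2-q$. We show that for bounded real functions $u$ and $h$ with
$\inf h>0$,
\begin{equation}\label{uh}
\sum_Q|Q|\,(D_Qu)^2\av h_Q^{-s}\le(9/\theta)^d\int_{\R^d}u^2h^{-s}.
\end{equation}
The lemma follows by taking $u=f$, $h=f+\epsilon$ and letting $\epsilon\to0$.

Let $d=1$ and $|I|>\delta$. Write $x=\av u_I$, $y=D_Iu$ and
$\av h_{I_\pm}=(1\pm t)\av h_I$, and define $\mu$ and $\sigma$ by
$(1\pm t)^s=\mu(1\pm\sigma)$. Since
$\frac{1+\sigma}{1-\sigma}=(\frac{1+t}{1-t})^s$, we have $|\sigma|\le|t|$. The
binomial series gives $\mu\le1-s\theta t^2/2\le1-\theta\sigma^2/4$. Therefore
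\[
\frac12\sum_\pm\frac{(x\pm y)^2}{(1\pm t)^s}
=\frac1\mu\Big(x^2+\frac{(y-\sigma x)^2}{1-\sigma^2}\Big)
\ge x^2+\frac\theta4(\sigma x)^2+(y-\sigma x)^2\ge x^2+\frac\theta8y^2 .
\]
With $B_I=|I|\av u_I^2\av h_I^{-s}$, this says that
\[
|I|(D_Iu)^2\av h_I^{-s}\le\frac8\theta\,(B_{I_+}+B_{I_-}-B_I).
\]
By telescoping, the left side of \eqref{uh} is at most
$(1+8/\theta)\sum_{|I|=\delta}B_I$. The Cauchy--Schwarz and Jensen inequalities
give $B_I\le\int_Iu^2h^{-s}$, and this settles the case $d=1$.

For $d>1$ write $Q=I\times J$. For fixed $J$, apply the case $d=1$ to $D_Ju$
and $\av h_J$, which are functions of the first variable. Then sum over $J$
under the integral sign, using \eqref{uh} in dimension $d-1$.
\end{proof}

For bounded $f\ge0$ define the nonlinear quantities
\[
H_If=|D_If|^{2/q}\av f_I^{1-2/q},\qquad H_Qf=H_{I_d}\cdots H_{I_1}f,
\]
where $H_If=0$ if $\av f_I=0$, and each factor again acts in its own variable.
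Since $|D_If|\le\av f_I$, we have $H_If\le\av f_I$. Using this inequality and
the one-dimensional case of Lemma \ref{bessel} in one variable at a time, we
get
\begin{equation}\label{H}
H_Qf\le\av f_Q,\qquad \sum_Q|Q|\,(H_Qf)^q\le(9/\theta)^d\int_{\R^d}f^q .
\end{equation}

The next lemma moves the differences from $v$ onto $f$. This idea, and that of
iterating a one-parameter inequality, are Merryfield's \cite{Me}; a version of
his inequality for multiparameter martingales was proved by Rey \cite{Rey}.
Here we need exponents $q$ close to one, with a constant independent of $q$.

\begin{lemma}\label{merry}
Let $R\subset\R^d$ be a dyadic rectangle with sides at least $\delta$, let $v$
be real and integrable on $R$, and let $f\ge0$ be bounded. Then
\[
\sum_{Q\subset R}|Q|\,(D_Qv)^2\av f_Q^q\le
16^d\sum_{Q\subset R}|Q|\,\av v_Q^2\,(H_Qf)^q .
\]
\end{lemma}

\begin{proof}
Let $d=1$ and $|I|>\delta$. Write $x=\av v_I$, $y=D_Iv$ and
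$\av f_{I_\pm}=(1\pm t)\av f_I$ with $|t|\le1$, so that
$(H_If)^q=t^2\av f_I^q$. As $1\le q\le2$, we have $(1\pm t)^q=\mu\pm\sigma$
with $\mu\ge1$ and $|\sigma|\le2|t|$. Hence
\[
\frac12\sum_\pm(x\pm y)^2(1\pm t)^q=\mu(x^2+y^2)+2\sigma xy
\ge x^2+\frac12y^2-8t^2x^2 .
\]
With $B_I=|I|\av v_I^2\av f_I^q$, it follows that
\[
|I|(D_Iv)^2\av f_I^q\le2(B_{I_+}+B_{I_-}-B_I)+16|I|\av v_I^2(H_If)^q .
\]
The first terms on the right add up to at most
$2\sum_{I\subset R,\,|I|=\delta}B_I$. For $|I|=\delta$, the summands on both
sides of the lemma are equal to $B_I$. This proves the case $d=1$.

For $d>1$ write $Q=I\times J$. Applying the case $d=1$ to $D_Jv$ and $\av f_J$
for each fixed $J$, we bound the left side of the lemma by
\[
16\sum_{I\times J\subset R}|I||J|\,\big(D_J\av v_I\big)^2
\big(H_I\av f_J\big)^q .
\]
By H\"older's inequality,
\[
|D_I\av f_J|\le\big\langle(H_If)^{q/2}\av f_I^{1-q/2}\big\rangle_J
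\le\av{H_If}_J^{q/2}\av f_{I\times J}^{1-q/2},
\]
that is, $H_I\av f_J\le\av{H_If}_J$. For each fixed $I$ we now apply the lemma
in dimension $d-1$ to the functions $\av v_I$ and $H_If$.
\end{proof}

We also need the dyadic form of an estimate of Solyanik \cite{So}; see also
Hagelstein and Parissis \cite{HP}. We include its short proof.

\begin{lemma}\label{soly}
Let $F\subset\R^d$ be measurable and $0<\eta<1$. If $B$ has finite measure and
is a union of dyadic rectangles $Q$ with $|F\cap Q|\le\eta^d|Q|$, then
$|F\cap B|\le d\eta|B|$.
\end{lemma}

\begin{proof}
Let $G_0=B\setminus F$. For $1\le i\le d$ let $G_i$ be the union of the dyadic
segments parallel to the $i$th axis in which $G_{i-1}$ has linear density at
least $1-\eta$. Taking maximal segments on each line gives
$(1-\eta)|G_i|\le|G_{i-1}|$.

Suppose that one of the rectangles $Q$ contains a point outside $G_d$. Then a
proportion greater than $\eta$ of the segment of $Q$ through this point in
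direction $d$ lies outside $G_{d-1}$. We repeat the argument at each of those
points in direction $d-1$, and so on. By Fubini's theorem,
$|F\cap Q|=|Q\setminus G_0|>\eta^d|Q|$, a contradiction. Thus $B\subset G_d$,
and $|B\setminus F|\ge(1-\eta)^d|B|\ge(1-d\eta)|B|$.
\end{proof}

\subsection{The proof of the covering theorem}

The main step is the following proposition. The order of the rectangles in it
is arbitrary, and no relation among the functions $v_j$ is assumed.

\begin{proposition}\label{key}
Let $R_1,\dots,R_N$ be dyadic rectangles in $\R^d$ with union $\Omega$, and let
$F\subset\Omega$ have positive measure. For each $j$ let $v_j\ge0$ be an
integrable function such that
\begin{enumerate}
\item[(i)] $v_j=0$ on $R_i$ for all $i<j$;
\item[(ii)] $\av{v_j}_Q\le1$ for every dyadic $Q\subset R_j$ with
$|Q\cap F|>0$.
\end{enumerate}
Then
\[
\sum_{j=1}^N\av{v_j}_{R_j}|F\cap R_j|\le
C_d\,|F|\log^d\big(e|\Omega|/|F|\big).
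\]
\end{proposition}

\begin{proof}
Take $\delta$ smaller than all sides of the $R_j$, and put
\[
\Lambda=\log(e|\Omega|/|F|)\ge1,\qquad\theta=\frac1{2d\Lambda},
\qquad q=1+\theta .
\]
Let $\mathcal Q$ be the family of dyadic rectangles with sides at least
$\delta$ that lie in some $R_j$. For $Q\in\mathcal Q$ let $j(Q)$ be the least
such $j$, and set $c_Q=|D_Qv_{j(Q)}|$. By (i),
\begin{equation}\label{once}
Q\subset R_j\ \text{ and }\ j\ne j(Q)\quad\Longrightarrow\quad
v_j=0\ \text{ on }Q .
\end{equation}
We apply \eqref{parseval} to $v_j$ and $\chi_F$ on $R_j$ and sum over $j$. By
\eqref{once} each $Q$ contributes at most once, so
\begin{equation}\label{step1}
\sum_j\av{v_j}_{R_j}|F\cap R_j|\le
\sum_{Q\in\mathcal Q}|Q|\,c_Q\,|D_Q\chi_F| .
\end{equation}

Let $G\subset F$ be measurable. We apply Lemma \ref{merry} to $v_j$ and
$\chi_G$ on $R_j$, sum over $j$, and use \eqref{once} again:
\[
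\sum_{Q\in\mathcal Q}|Q|\,c_Q^2\av{\chi_G}_Q^q
\le16^d\sum_{Q\in\mathcal Q}|Q|\,\av{v_{j(Q)}}_Q^2(H_Q\chi_G)^q
\le(144/\theta)^d|G| .
\]
The last step follows from \eqref{H} and (ii), because $H_Q\chi_G=0$ unless
$|Q\cap F|>0$. Combining this with Lemma \ref{bessel} by the Cauchy--Schwarz
inequality, we obtain
\begin{equation}\label{step2}
\sum_{Q\in\mathcal Q}|Q|\,c_Q\,|D_Q\chi_G|\,\av{\chi_G}_Q^{\theta}
\le(36/\theta)^d|G| .
\end{equation}

It remains to remove the factor $\av{\chi_G}_Q^\theta$. For $l=0,1,2,\dots$ set
\[
\mathcal Q_l=\{Q\in\mathcal Q:\ e^{-(l+1)d\Lambda}<\av{\chi_F}_Q\le
e^{-ld\Lambda}\},\qquad G_l=F\cap\bigcup_{Q\in\mathcal Q_l}Q .
\]
Rectangles that belong to no $\mathcal Q_l$ do not contribute to \eqref{step1}.
For $l\ge1$, Lemma \ref{soly} gives
\[
|G_l|\le d\,e^{-l\Lambda}|\Omega|=d\,e^{-(l-1)\Lambda-1}|F|\le d\,e^{-l}|F|,
\]
and the final bound is trivial for $l=0$. On $Q\in\mathcal Q_l$ we have
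$\chi_F=\chi_{G_l}$, and so $\av{\chi_{G_l}}_Q^\theta\ge e^{-(l+1)/2}$. Using
\eqref{step2} with $G=G_l$, we see that the right side of \eqref{step1} is at
most
\[
\sum_{l\ge0}e^{(l+1)/2}(36/\theta)^d\,d\,e^{-l}|F|=C_d\,\Lambda^d|F| .\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{covering}}]
Dividing $w$ by $\la$, we may assume that $\la=1$. If $i<j$ and $I_i$ meets
$I_j$, then $I_i\supset I_j$. Hence $E_j=I_j\times Y_j$, where
$Y_j=J_j\setminus\bigcup\{J_i:i<j,\ I_i\supset I_j\}$. Define on $\R^{n-1}$
\[
v_j(y)=\chi_{Y_j}(y)\,\av{w(\cdot,y)}_{I_j},\qquad\text{so that}\qquad
\av{v_j}_{J_j}=w(E_j)/|R_j| .
\]
Let $\Omega=\bigcup_jR_j$ and $F=\{T>t,\ \MR w\le1\}\subset\Omega$. Denote by
$\Omega_x$ and $F_x$ their sections at the value $x$ of the first variable.

Fix $x$, not an endpoint of any $I_j$, with $|F_x|>0$, and consider only the
indices $j$ with $x\in I_j$. The corresponding rectangles $J_j$ have union
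$\Omega_x$, and the functions $v_j$ satisfy condition (i) of Proposition
\ref{key}. If $Q\subset J_j$ and $|Q\cap F_x|>0$, then the interior of
$I_j\times Q$ contains a point at which $\MR w\le1$. Thus
$\av{v_j}_Q\le\av w_{I_j\times Q}\le1$, which is (ii). The proposition, with
$d=n-1$, yields
\[
t|F_x|\le\int_{F_x}T(x,y)\,dy\le
C|F_x|\log^{n-1}\big(e|\Omega_x|/|F_x|\big).
\]
So $|F_x|\le\exp(1-c_nt^{1/(n-1)})|\Omega_x|$, and integration in $x$ gives
\eqref{exp}.

Deleting the rectangles with $j\notin S$ only enlarges the remaining sets
$E_j$. Hence in \eqref{dual} we may assume that $S$ contains all indices, and
by homogeneity that $\tau=1$. Put $U=\exp(\frac12c_nT^{1/(n-1)})$. Considering
the cases $g\ge U$ and $g<U$, we find that
\[
gT\le Cg\log^{n-1}(e+g)+TU .
\]
We integrate this over $\Omega\cap\{\MR w\le1\}$. By \eqref{exp}, the integral
of $TU$ over that set is at most $C|\Omega|$, and \eqref{dual} follows.
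\end{proof}

\section{Proof of the estimates for arbitrary weights}\label{arbitrary}

\subsection{The linear case}

\begin{proposition}\label{linear}
Assume \eqref{order}. For every weight $w$, every locally integrable $f\ge0$
and every $\tau>0$,
\[
\sum_{j:\ \av f_{R_j}>\tau}w(E_j)\av f_{R_j}\le
C_n\int_{\rn}f\,L(f/\tau)\,\MR w\,dx .
\]
\end{proposition}

\begin{proof}
We may assume that $\tau=1$, that the right side is finite, and that $w$ is not
zero a.e. Then $W=\MR w$ is positive everywhere, and $f=0$ a.e.\ on
$\{W=\infty\}$. For $l\in\mathbf Z$ put
\[
f_l=f\chi_{\{2^{l-1}<W\le2^l\}},\qquad h_l=f\chi_{\{W>2^{l-1}\}} .
\]
If $\av f_{R_j}>1$, let $l_j$ be the largest integer $l$ with
$\av{h_l}_{R_j}>\frac12\av f_{R_j}$. It exists because $\av{h_l}_{R_j}$
decreases from $\av f_{R_j}$ to $0$ as $l$ runs through $\mathbf Z$. By
maximality,
\[
\av f_{R_j}\le2\av{f-h_{l_j+1}}_{R_j}=2\sum_{l\le l_j}\av{f_l}_{R_j}.
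\]
Let $S_l$ be the set of these $j$ for which $l_j\ge l$. For $j\in S_l$ we have
$\av{h_l}_{R_j}>1/2$, so $|\bigcup_{j\in S_l}R_j|\lesssim\int\Phi_n(h_l)$ by
\eqref{JMZ}. We apply \eqref{dual} with $g=f_l$ and $\la=2^l$. Since
$f_l\le h_l$, the sum to be estimated is at most
\[
2\sum_l\sum_{j\in S_l}w(E_j)\av{f_l}_{R_j}
\lesssim\sum_l2^l\int_{\{W>2^{l-1}\}}\Phi_n(f)\,dx
\le4\int_{\rn}\Phi_n(f)\,W\,dx .\qedhere
\]
\end{proof}

If $\av f_{R_j}>1$ for all $j$, then
$w(\bigcup_jR_j)\le\sum_jw(E_j)\av f_{R_j}$. In view of Section
\ref{reduction}, this proves \eqref{FS1} for every weight, with $C=C_n$.
Applying it to $f\chi_{\{f>t/2\}}$ at height $t/2$, we get
\begin{equation}\label{trunc}
w(\{\MR f>t\})\le\frac{C_n}t\int_{\{f>t/2\}}f\,L(f/t)\,\MR w\,dx .
\end{equation}

\begin{proof}[\textbf{Proof of Corollary \ref{strong}}]
For $m=1$, multiply \eqref{trunc} by $pt^{p-1}$ and integrate in $t$. As
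$\int_0^2u^{p-2}L(1/u)\,du<\infty$, this gives \eqref{FSp} with $C=C_{n,p}$.
The general case follows from $\cMR(\vec f\,)\le\prod_i\MR f_i$ and H\"older's
inequality.
\end{proof}

\subsection{The multilinear case}

Set $\psi(t)=t/L(1/t)$, $\psi(0)=0$, and
\[
\rho_i(t)=\psi(t)L(t)^{k-1}\quad\text{if }p_i=1,\qquad
\rho_i(t)=tL(t)^k\quad\text{if }p_i>1 .
\]
All these functions are increasing homeomorphisms of $[0,\infty]$. Given
$f_i\ge0$, we also set
\begin{equation}\label{gi}
g_i=f_iL(f_i)^{k-1}\quad\text{if }p_i=1,\qquad
g_i=f_iL(f_i)^k\quad\text{if }p_i>1 .
\end{equation}

\begin{lemma}\label{numeric}
{\rm(a)} If $t_1,\dots,t_m>0$ and $\prod_it_i>1$, then
$\prod_i\rho_i(t_i)\ge c_{m,n}>0$.

{\rm(b)} We have $\rho_i(\av{f_i}_R)\le\psi(\av{g_i}_R)$ if $p_i=1$, and
$\rho_i(\av{f_i}_R)\le\av{g_i}_R$ if $p_i>1$.
\end{lemma}

\begin{proof}
(a) Let $t_{i_0}>1$ be the largest of the $t_i$. Then $1/t_i\le t_{i_0}^{m-1}$,
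so $L(1/t_i)\lesssim L(t_{i_0})$. Thus $\rho_i(t_i)\gtrsim t_i/L(t_{i_0})$ if
$p_i=1$, while $\rho_i(t_i)\ge t_i$ if $p_i>1$. Let $k'$ be the number of
indices $i\ne i_0$ with $p_i=1$. Whether $p_{i_0}=1$ or not, we have
$\rho_{i_0}(t_{i_0})\gtrsim t_{i_0}L(t_{i_0})^{k'}$. Multiplying this by the
bounds for $i\ne i_0$ gives (a).

(b) The function $t\log^a(e+t)$ is convex for $a=0$ and for $a\ge1$. Both
assertions follow from Jensen's inequality, once we note that
$\rho_i(t)\le\psi(tL(t)^{k-1})$ when $p_i=1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Let $f_i\ge0$, $\la=1$ and $K_i=\|f_iL(f_i)^k\|_{L^{p_i}(\MR w)}$. We claim
that
\begin{equation}\label{weakrho}
\|\rho_i(\MR f_i)\|_{L^{p_i,\infty}(w)}\lesssim K_i .
\end{equation}
If $p_i>1$, then $\rho_i(\MR f_i)\le\MR g_i$ and \eqref{FSp} applies. If
$p_i=1$, then on $\{f_i>t/2\}$ we have
$L(f_i/t)\lesssim L(1/t)L(t)^{1-k}L(f_i)^k$. So \eqref{trunc} gives
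$w(\{\MR f_i>t\})\lesssim K_i/\rho_i(t)$ for all $t>0$, which is
\eqref{weakrho}. By Lemma \ref{numeric}(a),
\[
\{\cMR(\vec f\,)>1\}\subset\Big\{\prod_i\rho_i(\MR f_i)\ge c_{m,n}\Big\},
\]
and \eqref{maineq} follows from H\"older's inequality for weak spaces.

We turn to the sharpness. For $N$ large let $\Omega$ be the union of the
rectangles $R=\prod_{j=1}^n(0,a_j)$ with all $a_j\ge1$ and $|R|<N$. An
elementary integration gives $|\Omega|\approx N\log^{n-1}N$. Take
$f_i=\chi_{(0,1)^n}$ if $p_i=1$ and $f_i=\chi_\Omega$ if $p_i>1$, and multiply
by $N^k$ the entry to which $\Psi$ is applied. For each of these rectangles,
$\prod_i\av{f_i}_R=(N/|R|)^k>1$. The modified estimate with $\la=1$ would give
$|\Omega|^{1/p}\lesssim\Psi(N^k)|\Omega|^{1/p-k}$. Hence
$\Psi(N^k)\gtrsim|\Omega|^k\approx\Phi_n^{(k)}(N^k)$, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{unrelated}}]
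Define $b>n-1$ by $a=b(m-1)+n-1$, and let $\psi_b(t)=t\log^{-b}(e+1/t)$. Let
$R_1,\dots,R_N$ satisfy \eqref{big} and \eqref{order}. Given $g\ge0$, group the
indices according to $2^s\le\log(e+1/\av g_{R_j})<2^{s+1}$, $s=0,1,\dots$, and
apply Proposition \ref{linear} with $\tau=\exp(-2^{s+1})$. This gives
\[
\sum_jw_i(E_j)\psi_b(\av g_{R_j})\lesssim
\sum_{s\ge0}2^{s(n-1-b)}\int\Phi_n(g)\MR w_i\,dx
\lesssim\int\Phi_n(g)\MR w_i\,dx .
\]
Lemma \ref{numeric} and its proof remain valid with $\log^b(e+t)$ in place of
$L(t)$. So the functions $\tilde g_i=f_i\log^{b(m-1)}(e+f_i)$ satisfy
$\prod_i\psi_b(\av{\tilde g_i}_{R_j})\gtrsim1$ for every $j$. By two
applications of H\"older's inequality,
\[
\sum_j\nu_{\vec w}(E_j)\lesssim
\sum_j\prod_i\big(w_i(E_j)\psi_b(\av{\tilde g_i}_{R_j})\big)^{1/m}
\lesssim\prod_i\Big(\int\Phi_n(\tilde g_i)\MR w_i\,dx\Big)^{1/m}.
\]
Since $\Phi_n(\tilde g_i)\lesssim f_i\log^a(e+f_i)$, the theorem follows.
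\end{proof}

\section{Proof of the endpoint estimate in the multiple weight case}
\label{multiple}

\subsection{Separated families}

We call a finite family $\cS$ of dyadic rectangles \emph{$\eta$-separated} if
for each $R\in\cS$ the set
$P_R=R\setminus\bigcup_{R'\in\cS,\,R'\ne R}R'$ satisfies $|P_R|\ge\eta|R|$.
Such families go back to \cite{CF}. If $\cS$ is $\eta$-separated in $\R^d$,
with $\eta>0$, then for $g\ge0$ and $\tau>0$,
\begin{equation}\label{overlap}
\sum_{R\in\cS}\int_Rg\le C_{d,\eta}\Big(\int_{\R^d}g\log^{d-1}(e+g/\tau)
+\tau\Big|\bigcup_{R\in\cS}R\Big|\Big).
\end{equation}
For $d\ge2$ this follows from \eqref{dual} with $w=1$. For $d=1$ it is trivial,
because the intervals are disjoint.

Summing \eqref{overlap} over the possible sizes of the averages would cause the
same loss as in Theorem \ref{unrelated}. The next proposition avoids it. It may
be viewed as an analogue of the Lubell--Yamamoto--Meshalkin inequality for
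antichains.

\begin{proposition}\label{LYM}
Let $\cS$ be a $\frac12$-separated family in $\rn$. For all measurable
$f,w\ge0$,
\[
\sum_{R\in\cS}|R|\,\psi(\av f_R)\inf_Rw\le C_n\int_{\rn}\Phi_n(f)\,w\,dx .
\]
\end{proposition}

\begin{proof}
It suffices to treat $w=1$. Indeed, that case can be applied to
$f\chi_{\{w>u\}}$ and to the family $\{R\in\cS:\inf_Rw>u\}$, and the result
integrated over $u>0$.

Assume that $K=\int\Phi_n(f)<\infty$. For $s=0,1,2,\dots$ let
\[
\cS_s=\{R\in\cS:\ 2^s\le\log(e+1/\av f_R)<2^{s+1}\},\qquad
\Omega_s=\bigcup_{R\in\cS_s}R,
\]
and $\tau_s=\exp(-2^{s+2})$. For $R\in\cS_s$ we have $\av f_R>\exp(-2^{s+1})$,
so \eqref{JMZ} gives
\begin{equation}\label{taus}
\tau_s|\Omega_s|\lesssim\exp(-2^{s+1})\,2^{s(n-1)}K\lesssim K .
\end{equation}
Let $f_s$ be the restriction of $f$ to
$\Omega_s\setminus\bigcup_{s'<s}\Omega_{s'}$. We claim that for $s\le t$,
\begin{equation}\label{claim}
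\sum_{R\in\cS_t}\int_Rf_s\lesssim
2^{t(n-2)}\Big(2^s\int\Phi_n(f_s)+K\Big).
\end{equation}
This implies the proposition. Indeed, for $R\in\cS_t$ we have
$f=\sum_{s\le t}f_s$ on $R$ and $\psi(\av f_R)\le2^{-t(n-1)}\av f_R$, so that
\[
\sum_{R\in\cS}|R|\psi(\av f_R)\lesssim
\sum_{t\ge0}\sum_{s\le t}2^{-t}\Big(2^s\int\Phi_n(f_s)+K\Big)\lesssim K .
\]

To prove \eqref{claim}, let $R\in\cS_t$ and $x\in R\cap\Omega_s$, and choose
$R_0\in\cS_s$ containing $x$. Since $\cS$ is separated, $R_0$ is not a proper
subset of $R$. Corresponding sides of $R$ and $R_0$ are nested, so some side of
$R$ is contained in the corresponding side of $R_0$. Therefore
$R\cap\Omega_s=\bigcup_{i=1}^nR^{(i)}$, where $R^{(i)}$ is the union of the
full segments of $R$ in direction $i$ that are contained in $\Omega_s$. By
symmetry it is enough to estimate $\sum_{R\in\cS_t}\int_{R^{(1)}}f_s$.

Let $M_1$ be the dyadic maximal operator in the first variable, and put
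$g=\chi_{\Omega_s}M_1f_s$. Writing $R=I\times J\subset\R\times\R^{n-1}$, we
have
\begin{equation}\label{segment}
\int_{R^{(1)}}f_s\le|I|\int_Jg(z,y)\,dy\qquad\text{for every }z\in I .
\end{equation}
Let $Z_R$ be the set of $z\in I$ at which the section of $P_R$ has measure at
least $|J|/4$. Since $|P_R|\ge|R|/2$, we have $|Z_R|\ge|I|/4$. For fixed $z$,
the sections $J$ of those $R\in\cS_t$ with $z\in Z_R$ are distinct and form a
$\frac14$-separated family in $\R^{n-1}$. We average \eqref{segment} over
$Z_R$, sum over $R$, and apply \eqref{overlap} with $d=n-1$ and $\tau=\tau_t$
for each $z$. With $\varphi(u)=u\log^{n-2}(e+u)$, this gives
\[
\sum_{R\in\cS_t}\int_{R^{(1)}}f_s\lesssim
\int_{\rn}g\log^{n-2}(e+g/\tau_t)+\tau_t|\Omega_t|
\lesssim2^{t(n-2)}\int_{\rn}\varphi(g)+K .
\]
Finally, $g$ vanishes off $\Omega_s$ and
$|\{g>u\}|\le\frac2u\int_{\{f_s>u/2\}}f_s$. Together with \eqref{taus}, this
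yields
\begin{align*}
\int_{\rn}\varphi(g)&\le\varphi(\tau_s)|\Omega_s|
+\int_{\tau_s}^\infty\varphi'(u)\,|\{g>u\}|\,du\\
&\lesssim K+\int_{\rn}f_s\log^{n-2}(e+f_s)\log^+(2f_s/\tau_s)
\lesssim K+2^s\int_{\rn}\Phi_n(f_s),
\end{align*}
and \eqref{claim} is proved.
\end{proof}

\subsection{The proof of the endpoint estimate}

\begin{proof}[\textbf{Proof of Theorem \ref{bump}}]
Let $f_i\ge0$ and let $\mathcal F$ be a finite family of dyadic rectangles
satisfying \eqref{big}. We use a selection due to Rey; see
\cite[Theorem 2.1]{OR}. Choose $\cS\subset\mathcal F$ so as to maximize
\[
\Big|\bigcup_{R\in\cS}R\Big|-\frac12\sum_{R\in\cS}|R|,
\]
and let $\Omega=\bigcup_{R\in\cS}R$. Removing a rectangle does not increase
this quantity, so $\cS$ is $\frac12$-separated. Adding one does not increase it
either, so $|R\cap\Omega|\ge|R|/2$ for all $R\in\mathcal F$. Since $\MR$ is
bounded on $L^q(\nu)$ for some $q<\infty$,
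\begin{equation}\label{select}
\nu\Big(\bigcup_{R\in\mathcal F}R\Big)\le
\nu(\{\MR\chi_\Omega\ge1/2\})\lesssim\nu(\Omega)\le\sum_{R\in\cS}\nu(R).
\end{equation}

Let $g_i$ be as in \eqref{gi}. When $p_i>1$, put $s_i=(p_i'r)'<p_i$ and
$G_i=g_iw_i^{1/p_i}$. By H\"older's inequality,
\begin{equation}\label{holder}
\av{g_i}_R\le\av{G_i^{s_i}}_R^{1/s_i}
\big\langle w_i^{(1-p_i')r}\big\rangle_R^{1/(p_i'r)} .
\end{equation}
Define
\[
a_i(R)=|R|\,\psi(\av{g_i}_R)\inf_Rw_i\quad\text{if }p_i=1,\qquad
a_i(R)=|R|\,\av{G_i^{s_i}}_R^{p_i/s_i}\quad\text{if }p_i>1 .
\]
By Lemma \ref{numeric}, \eqref{bumpeq} and \eqref{holder}, every $R\in\cS$
satisfies
\[
\nu(R)\lesssim|R|\av\nu_R\prod_{p_i=1}\psi(\av{g_i}_R)^p
\prod_{p_i>1}\av{g_i}_R^p\lesssim\prod_{i=1}^ma_i(R)^{p/p_i}.
\]
As $\sum_ip/p_i=1$, it follows that
\begin{equation}\label{last}
\sum_{R\in\cS}\nu(R)\lesssim
\prod_{i=1}^m\Big(\sum_{R\in\cS}a_i(R)\Big)^{p/p_i}.
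\end{equation}
If $p_i=1$, Proposition \ref{LYM} gives
\[
\sum_{R\in\cS}a_i(R)\lesssim\int_{\rn}\Phi_n(g_i)\,w_i\,dx
\lesssim\int_{\rn}\Phi_n^{(k)}(f_i)\,w_i\,dx .
\]
If $p_i>1$ we argue as in \cite[Section 4]{GLPT}. The sets $P_R$ are disjoint
and $p_i/s_i>1$, so
\[
\sum_{R\in\cS}a_i(R)\le2\int_{\rn}\big(\MR(G_i^{s_i})\big)^{p_i/s_i}dx
\lesssim\int_{\rn}G_i^{p_i}\,dx
\lesssim\int_{\rn}\Phi_n^{(k)}(f_i)^{p_i}\,w_i\,dx .
\]
Inserting these bounds into \eqref{last} and \eqref{select}, we obtain
\eqref{multeq} by Section \ref{reduction}.
\end{proof}

\end{document}
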